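\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate[0]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
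\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Random walks on the torus under optimal moments]{Linear random walks on the torus under optimal moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that irreducible linear random walks on the torus equidistribute quantitatively as soon as they have a finite first moment, and that no weaker moment suffices. Stationary measures, in contrast, are classified without any moment assumption.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which moment assumptions are needed in the theory of linear random walks on the torus $\T^d=\R^d/\Z^d$, $d\geq 2$.
Let $\mu$ be a probability measure on $\SL_d(\Z)$ and let $g_1,g_2,\dots$ be independent with law $\mu$.
The walk started at $x$ is $x_n=g_n\cdots g_1x$, and its law is $\mu^{*n}*\delta_x$.
We write $\Gamma$ for the semigroup generated by the support of $\mu$, $\G$ for its Zariski closure, and $\norm{\ }$ for the Euclidean operator norm.
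The measure has an \emph{exponential moment} if $\norm{g}^\eps$ is integrable for some $\eps>0$, and a \emph{first moment} if
\[ \chi=\int\log\norm{g}\dd\mu(g)<\infty. \]

\begin{theorem}[Equidistribution with a first moment]\label{thm:easy}
Assume that:
\begin{enumerate}[label=(\alph*)]
\item $\mu$ has a finite first moment;
\item $\Gamma$ acts irreducibly on $\R^d$;
\item $\G$ is Zariski connected.
\end{enumerate}
Then $\mu^{*n}*\delta_x$ converges weakly to the Haar measure for every irrational $x\in\T^d$.
\end{theorem}

With an exponential moment, this is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} in the proximal case and to He and de Saxc\'e \cite{HS} in general. The latter ask in \cite[\S6.3]{HS} whether a first moment is enough.
Since then the algebraic hypotheses have been relaxed, by He, Lakrec and Lindenstrauss \cite{HLL} and by He and de Saxc\'e \cite{HS2}, always under an exponential moment.
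With a first moment, B\'enard and de Saxc\'e \cite{BdS} proved convergence of the Ces\`aro averages, building on Benoist--Quint \cite{bq2,bq3} and Eskin--Lindenstrauss \cite{EL}. B\'enard \cite{Benard} removed the averages for aperiodic measures having two convolution powers that are not mutually singular.
These last results hold on general homogeneous spaces, but give no rate.

Our main result is a quantitative form of Theorem~\ref{thm:easy}. The tail of $\mu$ enters only through a deviation probability for a sum of independent real variables:
\[ \Delta_n(\eps)=\PP\bigl[S_n\geq(\chi+\eps)n\bigr],\qquad S_n=\log\norm{g_1}+\dots+\log\norm{g_n}. \]

\begin{theorem}[Quantitative equidistribution with a first moment]\label{thm:main}
Assume (a), (b), (c), and let $\lambda_1$ be the top Lyapunov exponent of $\mu$.
For every $\lambda\in(0,\lambda_1)$ there is $C=C(\mu,\lambda)>0$ with the following property.
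If $x\in\T^d$, $t\in(0,1/2)$ and $a\in\Z^d\setminus\{0\}$ satisfy
\[ \abs{\widehat{\mu^{*n}*\delta_x}(a)}\geq t+\Delta_n(1/C)\quad\text{and}\quad n\geq C\log\frac{\norm{a}}{t}, \]
then there is a rational point $x'\in\T^d$ with denominator at most $(\norm{a}/t)^C$ such that $d(x,x')\leq e^{-\lambda n}$.
\end{theorem}

The law of large numbers gives $\Delta_n(\eps)\to0$, so Theorem~\ref{thm:easy} follows by Weyl's criterion.
Under an exponential moment $\Delta_n(\eps)$ decays exponentially and can be absorbed in $t$, so the main theorem of \cite{HS} is a special case.
Suppose that $x$ is diophantine, meaning that its distance to the rational points of denominator $q$ is at least $q^{-O(1)}$. Taking $t=\norm{a}e^{-cn}$ with $c>0$ small yields
\begin{equation}\label{eq:rate}
\abs{\widehat{\mu^{*n}*\delta_x}(a)}\ll \norm{a}e^{-cn}+\Delta_n(c)\qquad(a\neq0).
\end{equation}
If $\mu\{\log\norm{g}>s\}\ll s^{-p}$ for some $p>1$, then $\Delta_n(c)\ll n^{1-p}$ by the Fuk--Nagaev inequality \cite{Nagaev}.
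Both the moment assumption and this rate are best possible.

\begin{theorem}[Optimality]\label{thm:examples}
For every $d\geq2$ there is a diophantine point $x\in\T^d$ for which each of the following can be achieved by a probability measure $\mu$ whose support generates $\SL_d(\Z)$.
\begin{enumerate}
\item Given a function $\varphi\geq0$ with $\varphi(s)=o(s)$ at infinity: $\int\varphi(\log\norm{g})\dd\mu(g)$ is finite, and some limit point of $(\mu^{*n}*\delta_x)$ has an atom at $0$.
\item The sequence $\mu^{*n}*\delta_x$ converges to $\delta_0$.
\item Given $p>1$: one has $\mu\{\log\norm{g}>s\}\ll s^{-p}$ and, for large $n$,
\[ \max_{0<\norm{a}\leq n^p}\abs{\widehat{\mu^{*n}*\delta_x}(a)}\gg n^{1-p}. \]
\end{enumerate}
\end{theorem}

The existence of a counterexample with no moment condition was also left open in \cite[\S6.3]{HS}.
Such examples do not produce new stationary measures.
Say that $\G$ has \emph{no compact part} if there is no nonzero subspace of $\R^d$ on which $\G^\circ(\R)$ acts through a compact group. A \emph{torsion coset} is a translate of a subtorus of $\T^d$ by a rational point.

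\begin{theorem}[Stiffness without moments]\label{thm:stiff}
Let $\mu$ be any probability measure on $\SL_d(\Z)$ such that $\G$ is semisimple with no compact part.
Then every ergodic $\mu$-stationary probability measure on $\T^d$ is the average of the Haar measures on a finite $\Gamma$-orbit of torsion cosets. In particular, every stationary measure is $\Gamma$-invariant.
\end{theorem}

Furstenberg \cite{Furstenberg} suggested that stationary measures should be invariant for every $\mu$ whose support generates $\SL_d(\Z)$. This was proved in \cite{BFLM,bq1} under an exponential moment or for finite support, and in \cite{EL} under a first moment. Theorem~\ref{thm:stiff} confirms it with no restriction.
Its proof also gives a qualitative statement for reducible walks, known from \cite{HS2} under an exponential moment.

\begin{theorem}[Semisimple walks with a first moment]\label{thm:semisimple}
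Assume that $\mu$ has a finite first moment and that $\G$ is connected and semisimple with no compact part. If $\Gamma x$ is dense in $\T^d$, then $\mu^{*n}*\delta_x$ converges to the Haar measure.
\end{theorem}

\bigskip

As in \cite{HS}, we work in the algebra $E$ generated by $\Gamma$. The proof of Theorem~\ref{thm:main} runs as follows.
\begin{enumerate}[label=(\arabic*)]
\item A Fourier coefficient of $\mu^{*n}*\delta_x$ is the value of $\widehat{\mu^{*n}}$ at a point of the torus $\X$ dual to the integer points of $E$. The aim is to show that $\widehat{\mu^{*n}}$ is small away from the torsion points of $\X$.
\item We first consider a bounded number of independent long products, each conditioned to have typical size. The sum-product theorem gives Fourier decay for their product on an annulus near $0$.
\item An induction on the number of factors shows that the set of large Fourier coefficients is covered by few small balls. It must then lie near torsion points. This short argument replaces the granulation and bootstrap steps of \cite{BFLM,HS}.
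\item Unless $S_n$ is abnormally large, we can locate a stretch of the walk to which step (3) applies, and whose past is free of large steps at every scale. The stretch is chosen by looking at the large steps only. A drift inequality then brings us back to time $0$.
\end{enumerate}

Step (2) adapts \cite[\S3]{HS} and \cite[\S3]{HS2}. Step (4) combines a drift function in the manner of Eskin and Margulis \cite{EM} with a selection of times as in Pliss's lemma \cite{Pliss}; see \cite{BdS} for another treatment of drift under a first moment.
For Theorem~\ref{thm:stiff}, we wait for a long run of steps drawn from a fixed finite set, and then delete that run. Extracting a finitely supported part of $\mu$ is also the starting point of the moment-free estimates of Gou\"ezel \cite{Gouezel} and P\'eneau \cite{Peneau}.
Results of \cite{BdS,HS,HS2} are numbered as in the arXiv versions.

\section{Non-concentration and Fourier decay}\label{sc:decay}

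In Sections~\ref{sc:decay}--\ref{sc:rational}, $\mu$ satisfies (a), (b) and (c). Implied constants may depend on $\mu$. We put $e(t)=e^{2\pi it}$.

\subsection{Notation and quoted results}
Every $g\in\Gamma$ satisfies $\norm{g}\geq1$ and $\norm{g^{-1}}\leq\norm{g}^{d-1}$.
The group $\G$ is semisimple \cite[Lemma~8.5]{bq1}. By Furstenberg's theorems, see \cite[Chapter~4]{BQbook}, we have $\lambda_1>0$ and
\begin{equation}\label{eq:LLN}
\frac1n\int\log\frac{\norm{gv}}{\norm{v}}\dd\mu^{*n}(g)\longrightarrow\lambda_1\quad\text{uniformly in }v\in\R^d\setminus\{0\}.
\end{equation}

Let $E$ and $E_\Z$ be the real and the integral span of $\Gamma$, and let $D=\dim E$. The algebra $E$ is simple, so the form $\tr(w\xi)$ is nondegenerate on it. The ring $E_\Z$ is a lattice in $E$. By the Cayley--Hamilton theorem it contains $1$ and the inverses of the elements of $\Gamma$. Set
\[ \Lambda=\{\xi\in E\mid \tr(w\xi)\in\Z\text{ for all }w\in E_\Z\},\qquad \X=E/\Lambda, \]
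and give $\X$ the quotient metric. Each $w\in E_\Z$ acts on $\X$, on either side, as a $\norm{w}$-Lipschitz map.
Let $\sW_Q\subset\X$ be the set of points of order at most $Q$. It is invariant under both actions of $\Gamma$, and distinct points of its preimage in $E$ are at distance $\gg Q^{-2}$.

For a measure $\sigma$ on $E$ and $\xi\in E$, put $\hat\sigma(\xi)=\int e(\tr(g\xi))\dd\sigma(g)$. If $\sigma$ is carried by $E_\Z$, this is a function on $\X$. Multiplicative convolution satisfies
\begin{equation}\label{eq:conv}
\widehat{\sigma*\sigma'}(\xi)=\int\hat\sigma(g\xi)\dd\sigma'(g).
\end{equation}
We use Cramer's rule in the following form. If $w_1,\dots,w_D\in E_\Z$ are linearly independent and have norm at most $H$, there is an integer $1\leq q\ll H^D$ such that every $w\in E_\Z$ satisfies
\begin{equation}\label{eq:cramer}
qw=\sum_k m_kw_k\quad\text{with } m_k\in\Z,\quad \abs{m_k}\ll H^{D-1}\norm{w}.
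\end{equation}

Two substantial results are quoted. The first rests on the expansion theorem of Salehi Golsefidy and Varj\'u \cite{SGV} and needs no moment.

\begin{theorem}[Escape from hyperplanes, {\cite[Proposition~3.7]{HS}}]\label{thm:escape}
Let $\mu$ be a probability measure on $\SL_d(\Z)$ with $\G$ connected and semisimple. There is $c>0$ such that $\mu^{*n}\{f=0\}\ll_\mu e^{-cn}$ for every $n\geq1$ and every affine function $f$ of the matrix entries that has rational coefficients and does not vanish identically on $\G$.
\end{theorem}

The second generalizes a theorem of Bourgain \cite{Bourgain}. Here $\det_E(z)$ is the determinant of left multiplication by $z$ on $E$.

\begin{theorem}[Sum-product Fourier decay, {\cite[Theorem~2.1]{HS2}}]\label{thm:sumprod}
Given $\kappa>0$, there are $s\geq1$ and $\eps_*>0$ such that the following holds for $\tau\in(0,\eps_*\kappa)$ and $\delta>0$ small enough.
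Let $\eta=\eta_0+\eta_1$ be a probability measure on $E$, where $\eta_0,\eta_1\geq0$, $\eta_1(E)\leq\delta^\tau$, and
\begin{enumerate}
\item $\eta_0$ is supported in $B(0,\delta^{-\eps_*})$;
\item $\eta_0\{z\mid\abs{\det_E(z-x)}\leq\delta^{\eps_*}\}\leq\delta^\tau$ for all $x\in E$;
\item for $\rho\in[\delta,1]$, the $\rho$-neighborhood of any proper affine subspace has $\eta_0$-measure at most $\delta^{-\eps_*}\rho^\kappa$.
\end{enumerate}
Then $\abs{\int e(f(z))\dd\eta^{*s}(z)}\leq\delta^{\eps_*\tau}$ for all $f\in E^*$ with $\delta^{-1+\eps_*}\leq\norm{f}\leq\delta^{-1-\eps_*}$.
\end{theorem}

\subsection{Regular measures}
The next definition records what we shall know about a long product once it has been suitably conditioned.

\begin{definition}
Let $\eps\in(0,1]$, $\theta>0$, $\ell\geq1$, and put $R=e^{\lambda_1\ell}$. A probability measure $\sigma$ on $\Gamma$ is \emph{$(\eps,\theta)$-regular of length $\ell$} if
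\begin{enumerate}[label=(R\arabic*)]
\item $\sigma\leq4\mu^{*\ell}$;
\item $\norm{g}\leq R^{1+\eps}$ on the support of $\sigma$;
\item $\sigma\{g\mid\norm{gv}<R^{1-\eps}\norm{v}\}\leq R^{-\theta}$ for every $v\in\R^d$.
\end{enumerate}
\end{definition}

Write $\sigma_j=\sigma^{*j}$. Let $\xi\in E$, and choose a unit vector $v$ with $\norm{\xi v}=\norm{\xi}$. Applying (R3) repeatedly, starting from $\xi v$, we find for $j\leq1/\eps$
\begin{equation}\label{eq:growth}
\sigma_j\bigl\{g\mid R^{j-1}\norm{\xi}\leq\norm{g\xi}\leq R^{j+1}\norm{\xi}\bigr\}\geq1-jR^{-\theta}.
\end{equation}
It will be essential that the number of factors we use is independent of $\theta$. The following lemma is the linear case of the argument of \cite[Lemma~3.13]{HS}.

\begin{lemma}\label{lm:affine}
There is $c_1\in(0,1]$, depending only on $\mu$, such that for $\ell$ large, every regular $\sigma$ of length $\ell$ and every $i\geq1$:
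\begin{enumerate}
\item $\sigma_i(V)\leq R^{-c_1i}$ for every proper affine subspace $V\subset E$;
\item $\sigma_i\{g\mid\abs{f(g)-b}\leq R^{-2Di}\norm{f}\}\leq R^{-c_1i}$ for all $f\in E^*\setminus\{0\}$ and $b\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), we may replace $V$ by the affine span of $V\cap\Gamma$, which is defined over $\Q$. No proper affine subspace of $E$ contains $\G(\R)$, by \cite[Lemma~3.15]{HS}. Theorem~\ref{thm:escape} and (R1) therefore give $\sigma_i(V)\ll4^ie^{-ci\ell}$, whence (i).

Suppose that the points of the support of $\sigma_i$ satisfying the inequality in (ii) span $E$ affinely. Their differences then contain a basis $w_1,\dots,w_D\in E_\Z$ with $\norm{w_k}\leq2R^{2i}$ and $\abs{f(w_k)}\leq2R^{-2Di}\norm{f}$. By \eqref{eq:cramer}, $\norm{f}\ll R^{-2i}\norm{f}$, which is absurd for large $\ell$. So (ii) follows from (i).
\end{proof}

Weyl differencing turns this into a bound for the determinant.

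\begin{lemma}\label{lm:weyl}
There is $c_E>0$ with the following property. Let $Z_1,\dots,Z_D$ be independent random elements of $E$ such that $\PP[\abs{f(Z_k)-b}\leq\rho\norm{f}]\leq\beta$ for all $k$, $f\in E^*\setminus\{0\}$ and $b\in\R$. Then for every $x\in E$,
\[ \PP\bigl[\abs{\det\nolimits_E(Z_1+\dots+Z_D-x)}\leq c_E\rho^D\bigr]\leq(D\beta)^{2^{-D}}. \]
\end{lemma}

\begin{proof}
Let $\Phi\neq0$ be the symmetric $D$-linear form with $\Phi(z,\dots,z)=D!\det_E(z)$, and put $c_E=2^{-D}\norm{\Phi}$. Take independent copies $Z_k^0,Z_k^1$ of each $Z_k$ and set $Y_k=Z_k^0-Z_k^1$. Then
\[ \Phi(Y_1,\dots,Y_D)=\sum_{\omega\in\{0,1\}^D}(-1)^{\abs{\omega}}\det\nolimits_E(Z_1^{\omega_1}+\dots+Z_D^{\omega_D}-x). \]
Let $p$ be the probability to be bounded. By $D$ applications of the Cauchy--Schwarz inequality, all $2^D$ determinants are at most $c_E\rho^D$ in absolute value with probability at least $p^{2^D}$. In that case $\abs{\Phi(Y_1,\dots,Y_D)}\leq\rho^D\norm{\Phi}$.

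If $\Psi$ is a nonzero multilinear form, we can fix unit vectors in all its arguments but the first so as to get a linear form of norm $\norm{\Psi}$. Hence $\norm{\Psi(Y_k,\cdot)}>\rho\norm{\Psi}$ outside an event of probability $\beta$. Substituting $Y_1,\dots,Y_D$ in turn, we get $\abs{\Phi(Y_1,\dots,Y_D)}>\rho^D\norm{\Phi}$ outside an event of probability $D\beta$. Thus $p^{2^D}\leq D\beta$.
\end{proof}

\subsection{Fourier decay on an annulus}

\begin{proposition}\label{pr:decay}
There are integers $A\geq2d+2$ and $j_0\geq1$, depending only on $\mu$, with the following property. Given $J\geq j_0$ and $\theta>0$, there is $c_2>0$ such that for $\ell$ large, every $(1/J,\theta)$-regular $\sigma$ of length $\ell$ and every $j\in[j_0,J]$,
\[ \abs{\hat\sigma_j(\xi)}\leq R^{-c_2}\quad\text{for all }\xi\in E\text{ with }R^{A+1-j}\leq\norm{\xi}\leq R^{2A-1-j}. \]
\end{proposition}

\begin{proof}
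Put $K=4D+4$ and $\kappa=c_1/K$, and let $s,\eps_*$ be given by Theorem~\ref{thm:sumprod}. Fix an integer $A\geq\max\{2d+2,(KD+2)/\eps_*\}$, and set $j_1=2A+1$ and $j_0=sj_1$.

\smallskip\noindent\underline{Step 1:} Non-concentration at several scales.\\
Let $g$ be a product of $j_1$ independent elements of law $\sigma$, and $Z=R^{-j_1}g$. For $1\leq i\leq A$, write $g=u_ih_iv_i$, where $u_i$ and $v_i$ consist of $i$ factors each. Let $\Omega$ be the event that $\norm{h_i}\geq R^{j_1-2i-1}$ for all these $i$. By \eqref{eq:growth}, $\PP[\Omega^c]\leq j_1^2R^{-\theta}$. We claim that for $0\leq i\leq A$, $f\in E^*\setminus\{0\}$ and $b\in\R$,
\begin{equation}\label{eq:multi}
\PP\bigl[\Omega\text{ and }\abs{f(Z)-b}\leq R^{-Ki}\norm{f}\bigr]\leq2R^{-c_1i}.
\end{equation}
This is trivial for $i=0$. Otherwise write $f(w)=\tr(wF)$ with $F\in E$, so that $\norm{F}\asymp\norm{f}$, and fix $h_i$ with $\norm{h_i}\geq R^{j_1-2i-1}$. Choose a unit row vector $\phi$ and a unit column vector $y$ with $\norm{\phi h_i}=\norm{h_i}$ and $\norm{Fy}=\norm{F}$. By irreducibility and compactness, the linear form $w\mapsto\phi h_iwFy$ on $E$ has norm $\gg\norm{h_i}\norm{F}$. By Lemma~\ref{lm:affine}(ii) applied to $v_i$, outside an event of probability $R^{-c_1i}$,
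\[ \norm{h_iv_iF}\gg R^{-2Di}\norm{h_i}\norm{F}. \]
Now apply the same lemma to $u_i$ and the form $w\mapsto\tr(wh_iv_iF)$. Outside a further event of probability $R^{-c_1i}$, we get $\abs{f(Z)-b}\gg R^{-4Di-2i-1}\norm{f}$. For large $\ell$ this proves \eqref{eq:multi}.

\smallskip\noindent\underline{Step 2:} Application of the sum-product theorem.\\
Let $R^{A-j_0}\leq\norm{\xi}\leq R^{2A-j_0}$ and $\delta=(R^{j_0}\norm{\xi})^{-1}$. Then $\delta\geq R^{-2A}$ and $\delta^{-\eps_*}\geq R^{KD+2}$.
Let $\eta$ be the law of
\[ Z_1+\dots+Z_D-Z_{D+1}-\dots-Z_{2D}, \]
where the $Z_k$ are independent copies of $Z$. Let $\eta_0$ be the part of $\eta$ coming from the event that $\Omega$ holds for $Z_1$.

We check the hypotheses of Theorem~\ref{thm:sumprod}. Condition (i) holds because $\norm{Z}\leq R$.
For (iii), given $\rho\in[\delta,1]$, choose $i$ with $R^{-K(i+1)}<\rho\leq R^{-Ki}$. Then $0\leq i\leq A$. Conditioning on $Z_2,\dots,Z_{2D}$ and using \eqref{eq:multi}, we bound the measure in (iii) by $2R^{-c_1i}\leq2R\rho^\kappa\leq\delta^{-\eps_*}\rho^\kappa$.
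For (ii), condition on $Z_{D+1},\dots,Z_{2D}$ and apply Lemma~\ref{lm:weyl} with $\rho=R^{-K}$ and $\beta=2R^{-c_1}+j_1^2R^{-\theta}$. Since $\delta^{\eps_*}\leq c_ER^{-KD}$, the measure in (ii) is at most $(D\beta)^{2^{-D}}$.
This quantity and $\PP[\Omega^c]$ are both at most $R^{-2A\tau}\leq\delta^\tau$ if $\tau=\tau(\mu,\theta)$ is small enough and $\ell$ is large.

The theorem gives $\abs{\widehat{\eta^{*s}}(R^{j_0}\xi)}\leq\delta^{\eps_*\tau}$. H\"older's inequality, applied to each of the $s$ factors as in \cite[Lemma~2.10]{HS}, yields
\[ \abs{\hat\sigma_{j_0}(\xi)}^{(2D)^s}\leq\widehat{\eta^{*s}}(R^{j_0}\xi)\leq R^{-A\eps_*\tau}. \]

\smallskip\noindent\underline{Step 3:} Longer products.\\
For $j$ and $\xi$ as in the statement, $\hat\sigma_j(\xi)=\int\hat\sigma_{j_0}(g\xi)\dd\sigma_{j-j_0}(g)$. By \eqref{eq:growth}, $g\xi$ lies in the annulus of Step 2 outside a set of measure $JR^{-\theta}$. The proposition follows.
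\end{proof}

\section{The set of large Fourier coefficients}\label{sc:spectrum}

We now pass from a small annulus to the whole torus $\X$.

\begin{proposition}\label{pr:major}
There are integers $J\geq2$ and $M\geq1$, depending only on $\mu$, with the following property. Given $\theta>0$, there is $c_3>0$ such that for $\ell$ large, every $(1/J,\theta)$-regular $\sigma$ of length $\ell$, and $Q=R^M$,
\[ d(\xi,\sW_Q)>Q^{-3}\quad\Longrightarrow\quad\abs{\hat\sigma_J(\xi)}\leq R^{-c_3}. \]
\end{proposition}

We fix the parameters at once:
\[ i=\Bigl\lceil\frac{j_0D+3}{c_1}\Bigr\rceil,\qquad M=2iD+1,\qquad J_1=4M+A+1,\qquad J=J_1+i. \]
Let $c_2$ be given by Proposition~\ref{pr:decay} for $J$ and $\theta$. Put
\[ r_j=R^{A+1-j},\qquad r_j'=R^{2A-1-j},\qquad\Spec_j(t)=\{\xi\in\X\mid\abs{\hat\sigma_j(\xi)}\geq t\}, \]
and let $N_j(t)$ be the largest cardinality of an $r_j$-separated subset of $\Spec_j(t)$.

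\subsection{Removing one factor}
The first half of the next proof is Bourgain's familiar observation that differences of large Fourier coefficients tend to be large; compare \cite[\S4.2]{HS}.

\begin{lemma}\label{lm:cover}
If $\ell$ is large, $j_0<j\leq J$ and $t^2\geq2R^{-c_2}$, then
\[ N_j(t)\leq4t^{-3}N_{j-1}(t/2). \]
\end{lemma}

\begin{proof}
Let $Y\subset\Spec_j(t)$ be $r_j$-separated. Suppose that $k$ points $y_1,\dots,y_k$ of $Y$ lie in a ball of radius $r_j'/2$. Their nonzero differences have representatives in the annulus of Proposition~\ref{pr:decay}. Choose $\zeta_m$ of modulus one with $\zeta_m\hat\sigma_j(y_m)\geq t$. By the Cauchy--Schwarz inequality,
\[ k^2t^2\leq\int\Bigl|\sum_m\zeta_me(\tr(gy_m))\Bigr|^2\dd\sigma_j(g)\leq\sum_{m,m'}\abs{\hat\sigma_j(y_m-y_{m'})}\leq k+\frac{k^2t^2}{2}. \]
Hence $k\leq2t^{-2}$, and a maximal $r_j'/2$-separated subset $Y'\subset Y$ has $\abs{Y'}\geq t^2\abs{Y}/2$.

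For each $y\in Y'$, \eqref{eq:conv} shows that $gy\in\Spec_{j-1}(t/2)$ for a set of $g$ of $\sigma$-measure at least $t/2$. So some $g$ in the support of $\sigma$ sends at least $t\abs{Y'}/2$ points of $Y'$ into $\Spec_{j-1}(t/2)$. Since $\norm{g^{-1}}\leq R^{2d-2}$ and $A\geq2d+2$, the mutual distances of the images are at least $R^{2-2d}r_j'/2\geq r_{j-1}$.
\end{proof}

\subsection{From few balls to torsion points}
We conclude with a diophantine argument in the spirit of \cite[Proposition~5.2]{HS}.

\begin{proof}[Proof of Proposition~\ref{pr:major}]
Let $t=R^{-c}$ with $c=\min\{c_2/3,1/(6J)\}$. We apply Lemma~\ref{lm:cover} for $j=J_1,J_1-1,\dots,j_0+1$, and then the volume bound $N_{j_0}\ll r_{j_0}^{-D}\leq R^{j_0D}$. This gives $N_{J_1}(t)\ll t^{-3J}R^{j_0D}$. So, for large $\ell$, the set $\Spec_{J_1}(t)$ is covered by at most $R^{j_0D+1}$ balls of radius $r_{J_1}=Q^{-4}$.

Suppose that $\abs{\hat\sigma_J(\xi)}\geq2t$. By \eqref{eq:conv}, $g\xi\in\Spec_{J_1}(t)$ for a set of $g$ of $\sigma_i$-measure at least $t$. Hence one of the balls contains $g\xi$ for a set of $g$ of measure at least $R^{-j_0D-2}>R^{-c_1i}$. By Lemma~\ref{lm:affine}(i), this set spans $E$ affinely. Taking differences, we find linearly independent $w_1,\dots,w_D\in E_\Z$ with
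\[ \norm{w_k}\leq2R^{2i}\quad\text{and}\quad d(w_k\xi,0)\leq2Q^{-4}. \]
By \eqref{eq:cramer} with $w=1$, there is an integer $1\leq q\ll R^{2iD}$ with $d(q\xi,0)\ll R^{2iD}Q^{-4}$. As $Q=R^{2iD+1}$, we get $q\leq Q$ and $d(\xi,\sW_Q)\leq Q^{-3}$ for large $\ell$. So $c_3=c/2$ works.
\end{proof}

\section{Large steps and concentration near rational points}\label{sc:rational}

Theorem~\ref{thm:main} will be deduced from the following bound for exponential sums.

\begin{theorem}[Exponential sums along the walk]\label{thm:sums}
For every $\lambda\in(0,\lambda_1)$ there is $C>0$ such that for $t\in(0,1/2)$, $n\geq C\log(1/t)$ and $\xi\in\X$,
\[ d(\xi,\sW_{t^{-C}})>e^{-\lambda n}\quad\Longrightarrow\quad\abs{\widehat{\mu^{*n}}(\xi)}<t+\Delta_n(1/C). \]
\end{theorem}

In this section, implied constants may also depend on $\lambda$.

\subsection{Light and heavy blocks}
Let $J,M$ be as in Proposition~\ref{pr:major}. We choose further parameters, in order. First fix $\eps\in(0,1/J]$ with
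\begin{equation}\label{eq:eps}
(1-\eps)^2\lambda_1-d(\chi+4)\eps>\lambda.
\end{equation}
For an integer $k_0$, cut the walk into \emph{blocks}
\[ \gamma_i=g_{ik_0}\cdots g_{(i-1)k_0+1},\qquad z_i=S_{ik_0}-S_{(i-1)k_0}\geq\log\norm{\gamma_i}, \]
and put $\lambda_*=k_0\lambda_1$. By the definition of $\lambda_1$ and \eqref{eq:LLN}, we can fix $k_0$ so that, for all unit vectors $v$,
\begin{equation}\label{eq:k0}
\EE\log\norm{\gamma_1}\leq(1+\eps/4)\lambda_*,\qquad\EE\log\norm{\gamma_1v}\geq(1-\eps/4)\lambda_*.
\end{equation}
Set
\[ \eps'=\frac{\eps\lambda_*}{4d},\qquad\eps_1=\min\Bigl\{\eps,\frac{\eps\eps'}{20J}\Bigr\}. \]
Given $L\geq\lambda_*$, call the $i$-th block \emph{light} if $z_i\leq L$ and \emph{heavy} otherwise. Put $y_i=0$ in the first case and $y_i=z_i$ in the second.
Since $z_1$ is integrable and $\abs{\log\norm{\gamma_1v}}\leq dz_1$, we can fix $L$ so large that $\EE y_1\leq\eps_1$ and that \eqref{eq:k0} holds conditionally on $z_1\leq L$, with $\eps/3$ in place of $\eps/4$.

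Let $\cH$ be the $\sigma$-algebra generated by all the $y_i$. Conditionally on $\cH$, the blocks are independent. There is $\alpha>0$ such that for all $i$ and all unit vectors $v$,
\begin{equation}\label{eq:moments}
\begin{aligned}
\EE\bigl[\norm{\gamma_i}^\alpha\mid\cH\bigr]&\leq e^{\alpha((1+\eps/2)\lambda_*+y_i)},\\
\EE\bigl[\norm{\gamma_iv}^{-\alpha}\mid\cH\bigr]&\leq p_i:=e^{-\alpha((1-\eps/2)\lambda_*-dy_i)}.
\end{aligned}
\end{equation}
For a light block, the logarithms are bounded by $dL$, and \eqref{eq:moments} follows for small $\alpha$ from a second order expansion of the exponential. For a heavy block, $y_i>\lambda_*$, so the inequalities hold pointwise; indeed $\norm{\gamma_i}\leq e^{y_i}$ and $\norm{\gamma_i^{-1}}^\alpha\leq e^{\alpha(d-1)y_i}\leq p_i$.

Now let $r$ be a large integer, and put $\ell=rk_0$, $R=e^{\lambda_*r}$ and $Q=R^M$. A \emph{run} is a sequence of $r$ consecutive blocks. It is \emph{quiet} if the sum of its $y_i$ is at most $\eps'r$. Let $\tilde\sigma$ be the law of the product of a run, conditioned on the run being quiet.

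\begin{lemma}\label{lm:quiet}
There is $c_4>0$ such that for large $r$, $\abs{\widehat{\tilde\sigma^{*J}}(\xi)}\leq R^{-c_4}$ whenever $d(\xi,\sW_Q)>Q^{-3}$.
\end{lemma}

\begin{proof}
As $\EE y_1\leq\eps'/2$, a run is quiet with probability at least $1/2$. So $\tilde\sigma\leq2\mu^{*\ell}$. Multiplying the inequalities \eqref{eq:moments} along a quiet run, we get for unit vectors $v$
\[ \int\norm{g}^\alpha\dd\tilde\sigma(g)\leq R^{\alpha(1+3\eps/4)},\qquad\int\norm{gv}^{-\alpha}\dd\tilde\sigma(g)\leq R^{-\alpha(1-3\eps/4)}. \]
Thus each of the sets $\{\norm{g}>R^{1+\eps}\}$ and $\{\norm{gv}<R^{1-\eps}\}$ has $\tilde\sigma$-measure at most $R^{-\alpha\eps/4}$. Let $\sigma$ be $\tilde\sigma$ conditioned on $\norm{g}\leq R^{1+\eps}$. For large $r$ it is $(1/J,\alpha\eps/8)$-regular, and $\sigma_J-\tilde\sigma^{*J}$ has total variation at most $2JR^{-\alpha\eps/4}$. We conclude by Proposition~\ref{pr:major}.
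\end{proof}

\subsection{Drifting away from torsion points}

\begin{lemma}\label{lm:drift}
Let $k\geq1$, and let $\xi\in\X$ satisfy $d(\xi,\sW_Q)\geq e^{-(1-\eps)\lambda_*k}$. On the event
\begin{equation}\label{eq:pliss}
y_{j+1}+\dots+y_k\leq\eps'(k-j+r)\quad\text{for all }0\leq j<k,
\end{equation}
we have $\PP[d(\gamma_k\cdots\gamma_1\xi,\sW_Q)\leq Q^{-3}\mid\cH]\ll Q^{-\alpha/2}$.
\end{lemma}

\begin{proof}
Put $\psi(\zeta)=d(\zeta,\sW_Q)^{-\alpha}$ for $\zeta\notin\sW_Q$. We claim that
\begin{equation}\label{eq:drift}
\EE[\psi(\gamma_i\zeta)\mid\cH]\leq p_i\psi(\zeta)+O(Q^{2\alpha}).
\end{equation}
One always has $\psi(\gamma_i\zeta)\leq\norm{\gamma_i^{-1}}^\alpha\psi(\zeta)$. This gives \eqref{eq:drift} if the block is heavy. It also gives \eqref{eq:drift} if the block is light and $d(\zeta,\sW_Q)\geq c_0Q^{-2}$, for any fixed $c_0>0$.

In the remaining case, write $\zeta=\zeta_0+w$ with $\zeta_0\in\sW_Q$, $w\in E$ and $\norm{w}=d(\zeta,\sW_Q)<c_0Q^{-2}$. Choose $c_0$ small in terms of $L$. Since $\sW_Q$ is invariant and $\gg Q^{-2}$-separated, we then have $d(\gamma_i\zeta,\sW_Q)=\norm{\gamma_iw}$. Take a unit vector $v$ with $\norm{wv}=\norm{w}$. As $\norm{\gamma_iw}\geq\norm{\gamma_iwv}$, the claim follows from \eqref{eq:moments}.

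Under \eqref{eq:pliss}, $p_{j+1}\cdots p_k\leq R^{\alpha/4}e^{-\alpha(1-\eps)\lambda_*(k-j)}$. Iterating \eqref{eq:drift}, we obtain
\[ \EE[\psi(\gamma_k\cdots\gamma_1\xi)\mid\cH]\ll R^{\alpha/4}\bigl(e^{-\alpha(1-\eps)\lambda_*k}\psi(\xi)+Q^{2\alpha}\bigr)\ll Q^{5\alpha/2}. \]
Markov's inequality at the level $Q^{3\alpha}$ finishes the proof.
\end{proof}

\subsection{Choosing a window}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Let $r$ and $n/r$ be large, and suppose that $d(\xi,\sW_Q)>e^{-\lambda n}$. Put $n'=\lfloor n/k_0\rfloor$ and $n''=\lceil(1-\eps)n'\rceil$.

\smallskip\noindent\underline{Step 1:} The exceptional event.\\
Let $\cB$ be the event that $S_n\geq(\chi+\eps_1/k_0)n$, or that
\[ \sum_{i\leq N}(z_i-y_i)<(\chi k_0-2\eps_1)N\quad\text{for }N=n'\text{ or }N=n''. \]
The variables $z_i-y_i$ are independent, lie in $[0,L]$, and have mean at least $\chi k_0-\eps_1$. By Hoeffding's inequality,
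$\PP[\cB]\leq\Delta_n(\eps_1/k_0)+2e^{-c_5n}$ for some $c_5>0$.
Outside $\cB$, subtracting the two lower bounds from the upper bound on $S_n$ gives, for large $n$,
\begin{equation}\label{eq:outside}
\sum_{i\leq n'}y_i\leq4\eps_1n'\qquad\text{and}\qquad S_n-S_{k_0n''}\leq(\chi+4)\eps n.
\end{equation}

\smallskip\noindent\underline{Step 2:} Existence of a good window.\\
The $m$-th \emph{window} consists of the blocks with index in $((m-1)Jr,mJr]$, and we divide it into $J$ runs. Let $Y_m$ be the sum of its $y_i$. Call it \emph{good} if
\begin{enumerate}[label=(G\arabic*)]
\item $Y_{m-h}+\dots+Y_{m-1}\leq\eps'rh$ for all $1\leq h<m$;
\item its $J$ runs are quiet.
\end{enumerate}
Let $m_*$ be the index of the first good window contained in $(n'',n']$, if there is one. It is $\cH$-measurable.

We show that $m_*$ exists outside $\cB$. Among the windows contained in $[1,n']$, at most $4\eps_1n'/(\eps'r)$ fail (G2), by \eqref{eq:outside}. The same bound holds for (G1). To see this, take the largest failing index $m$ and a witnessing interval $[m-h,m-1]$, then the largest failing index $m'\leq m-h$, and so on. The resulting intervals are disjoint, they contain $m-1$ for every failing $m$, and their total length is at most $\sum_{i\leq n'}y_i/(\eps'r)$. On the other hand, $(n'',n']$ contains at least $\eps n'/(2Jr)$ windows, and this exceeds $8\eps_1n'/(\eps'r)$.

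\smallskip\noindent\underline{Step 3:} Cancellation inside the window.\\
When $m_*$ exists, write $g_n\cdots g_1=uwv$, where $w$ is the product over the window $m_*$ and $v=\gamma_k\cdots\gamma_1$ with $k=(m_*-1)Jr$.
The event $\{m_*=m\}$ is the intersection of (G2) for the $m$-th window with an event depending only on earlier blocks. Conditionally on it, $u$, $w$ and $v$ are therefore independent, and $w$ has law $\tilde\sigma^{*J}$.
Since $\tr(uwv\xi)=\tr(w\,v\xi u)$, integrating over $w$ and using Lemma~\ref{lm:quiet} gives
\[ \abs{\widehat{\mu^{*n}}(\xi)}\leq R^{-c_4}+\PP\bigl[m_*\text{ does not exist, or }d(v\xi u,\sW_Q)\leq Q^{-3}\bigr]. \]
By \eqref{eq:outside} and Step 2, the last probability is at most
\begin{equation}\label{eq:last}
\PP[\cB]+\PP\bigl[m_*\text{ exists, }\norm{u}\leq e^{(\chi+4)\eps n},\ d(v\xi u,\sW_Q)\leq Q^{-3}\bigr].
\end{equation}

\smallskip\noindent\underline{Step 4:} Going back to time zero.\\
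Condition on $\cH$ and on $u$, and assume that $\norm{u}\leq e^{(\chi+4)\eps n}$. Since $k\geq(1-\eps)n'$, inequality \eqref{eq:eps} gives, for large $n$,
\[ d(\xi u,\sW_Q)\geq\norm{u^{-1}}^{-1}d(\xi,\sW_Q)\geq e^{-d(\chi+4)\eps n-\lambda n}\geq e^{-(1-\eps)\lambda_*k}. \]
Moreover (G1) implies \eqref{eq:pliss}, because the sum there is at most $\eps'r\lceil(k-j)/(Jr)\rceil$. By Lemma~\ref{lm:drift} applied to $\xi u$, the second term of \eqref{eq:last} is $O(Q^{-\alpha/2})$. Altogether,
\[ \abs{\widehat{\mu^{*n}}(\xi)}\leq R^{-c_4}+O(Q^{-\alpha/2})+2e^{-c_5n}+\Delta_n(\eps_1/k_0). \]
Take $r=\lceil C_1\log(1/t)\rceil$ with $C_1$ large, and then $C\geq k_0/\eps_1$ large in terms of $C_1$. For $n\geq C\log(1/t)$, the ratio $n/r$ is as large as required, $Q\leq t^{-C}$, and the first three terms add up to less than $t$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}
View $a$ as a row vector and lift $x$ to $\R^d$. There is a unique $\xi\in E$ with $\tr(w\xi)=awx$ for all $w\in E$, and then
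\[ \widehat{\mu^{*n}*\delta_x}(a)=\widehat{\mu^{*n}}(\xi). \]
Fix $\lambda'\in(\lambda,\lambda_1)$, let $C'$ be the corresponding constant in Theorem~\ref{thm:sums}, and take $C\geq C'$. We obtain $q_0\leq t^{-C'}$ such that, for every $w\in E_\Z$, the number $awx$ lies within $O(\norm{w}e^{-\lambda'n})$ of $\frac{1}{q_0}\Z$.

By irreducibility, $aE$ is the whole space of row vectors. So a fixed basis of $E_\Z$ contains elements $w_1,\dots,w_d$ such that the integer matrix $P$ with rows $aw_k$ is invertible. We have $1\leq\abs{\det P}\ll\norm{a}^d$ and $\norm{P^{-1}}\ll\norm{a}^{d-1}$. Since $Px$ is within $O(e^{-\lambda'n})$ of $\frac{1}{q_0}\Z^d$, the point $x$ is within $O(\norm{a}^{d-1}e^{-\lambda'n})$ of a rational point with denominator at most $q_0\abs{\det P}$. For $C$ large enough, this is the desired conclusion.\qed

\section{Stationary measures}\label{sc:stationary}

In this section no moment is assumed unless stated. Theorems~\ref{thm:stiff} and~\ref{thm:semisimple} both come from the following statement.

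\begin{proposition}\label{pr:limit}
Assume that $\G$ is connected and semisimple with no compact part, and let $\nu$ be a probability measure on $\T^d$. If $\nu_n=\mu^{*n}*\nu$ does not converge to the Haar measure, then some limit point of $(\nu_n)$ gives positive mass to a proper torsion coset.
\end{proposition}

\subsection{Deleting a run of steps}
By \cite[Lemma~3.4]{HS}, $\Gamma$ has a finitely generated Zariski dense subsemigroup. Hence a finite subset of the support of $\mu$ generates such a subsemigroup. Let $\mu_0$ be the uniform measure on this subset. The point of the next lemma is its uniformity in the frequency $b$.

\begin{lemma}\label{lm:uniform}
For every $t\in(0,1/2)$ there is an integer $q\geq1$ such that for every $\eta>0$ there is $m\geq1$ with the following property. For all $b\in\Z^d$ and $y\in\T^d$,
\[ \abs{\widehat{\mu_0^{*m}*\delta_y}(b)}\geq t\quad\Longrightarrow\quad d(q\langle b,y\rangle,\Z)\leq\eta. \]
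\end{lemma}

\begin{proof}
The algebra $E$ is now semisimple, its trace form is still nondegenerate, and we define $\X$ as before. We use the following case of \cite[Theorem~1.1]{HS2}. Consider a finitely supported linear walk on a torus whose Zariski closure is connected and semisimple with no compact part, and a frequency $a_0$ whose orbit spans the dual space. If the law at time $m\geq C\log(1/t)$ has a Fourier coefficient of modulus at least $t$ at $a_0$, then the starting point is within $Ce^{-cm}$ of a point of order at most $t^{-C}$. Here $C,c>0$ depend only on the walk and on $a_0$.

Apply this to $\mu_0$ acting on $\X$ by left multiplication, with $a_0(\xi)=\tr\xi$. There is no compact part because $E$ is a submodule of $(\R^d)^d$. The orbit of $a_0$ consists of the forms $\tr(g\,\cdot)$, which span $E^*$. Take for starting point the element $\xi$ with $\tr(w\xi)=\langle b,wy\rangle$ for $w\in E_\Z$. The Fourier coefficient at $a_0$ is then $\widehat{\mu_0^{*m}*\delta_y}(b)$, while $\tr\xi=\langle b,y\rangle$. So the lemma holds with $q=\lfloor t^{-C}\rfloor!$ and $m$ large.
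\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:limit}]
There are $a\neq0$ and $t\in(0,1/2)$ with $\abs{\hat\nu_n(a)}\geq3t$ for infinitely many $n$. Let $q$ be given by Lemma~\ref{lm:uniform}. Fix $\eta>0$ and the corresponding $m$, and put
\[ A_\eta=\{x\in\T^d\mid d(q\langle a,x\rangle,\Z)\leq\eta\}. \]
The lemma, applied with $b=ag$, shows that for all $g\in\SL_d(\Z)$ and $y\in\T^d$,
\begin{equation}\label{eq:delete}
\bigl|(\delta_g*\mu_0^{*m}*\delta_y)^\wedge(a)\bigr|\leq t+\mathbf{1}_{A_\eta}(gy).
\end{equation}
Write $\mu^{*m}=p\mu_0^{*m}+\mu'$ with $p\in(0,1)$ and $\mu'\geq0$. Let $k=\lceil p^{-1}\log(1/t)\rceil$, so that $(1-p)^k\leq t$. For $n\geq mk$, we decompose according to the last occurrence of $\mu_0^{*m}$:
\[ \nu_n=\sum_{j=0}^{k-1}p\,\mu'^{*j}*\mu_0^{*m}*\nu_{n-m(j+1)}+\mu'^{*k}*\nu_{n-mk}. \]
Integrating \eqref{eq:delete} and using $\mu'^{*j}\leq\mu^{*mj}$, we find
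\[ \abs{\hat\nu_n(a)}\leq2t+p\sum_{j=0}^{k-1}\bigl(\mu'^{*j}*\nu_{n-m(j+1)}\bigr)(A_\eta)\leq2t+pk\,\nu_{n-m}(A_\eta). \]
Since $pk\leq1+\log(1/t)$, it follows that $\nu_{n-m}(A_\eta)\geq t':=t/(1+\log(1/t))$ for infinitely many $n$.

So for each $\eta$, some limit point gives mass at least $t'$ to the closed set $A_\eta$. The set of limit points is compact, and $t'$ does not depend on $\eta$. Hence one limit point gives mass at least $t'$ to $A_0$, which is a finite union of proper torsion cosets.
\end{proof}

\subsection{Cosets of maximal mass}
The rest is the classical maximum principle. Note that two distinct torsion cosets of dimension $k$ intersect in a finite union of torsion cosets of smaller dimension.

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
Let $\nu$ be stationary and ergodic, and let $k\leq d$ be the least dimension of a torsion coset of positive mass. Distinct $k$-dimensional torsion cosets are disjoint up to $\nu$-null sets, so those of maximal mass form a finite family. The identity $\nu(H)=\int\nu(g^{-1}H)\dd\mu(g)$ shows that $\Gamma$ permutes this family. By ergodicity, $\nu$ is carried by a single orbit of such cosets, which all have the same mass. If $k=0$ we are done.

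Otherwise let $H=y+S$ be one of these cosets, with $y$ rational and $S$ a subtorus. In the group generated by $\Gamma$, choose a normal subgroup $\Gamma_1$ of finite index that lies in $\G^\circ$, fixes $y$ and preserves $S$. Let $\tau$ be the first time $n\geq1$ at which $g_1\cdots g_n\in\Gamma_1$; it is almost surely finite. Let $\mu_1$ be the law of $g_1\cdots g_\tau$. Its support generates $\Gamma\cap\Gamma_1$, which is Zariski dense in $\G^\circ$.

For continuous $f$, the sequence $\int f(g_1\cdots g_nx)\dd\nu(x)$ is a bounded martingale. By optional stopping, $\nu$ is $\mu_1$-stationary, and so is its restriction to $H$. After translating by $-y$ and normalizing, this restriction is a $\mu_1$-stationary measure on $S$ that charges no proper torsion coset. The image of $\G^\circ$ acting on the Lie algebra of $S$ is connected and semisimple with no compact part. By Proposition~\ref{pr:limit}, the measure is the Haar measure of $S$.

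The last assertion follows by ergodic decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
Suppose that the conclusion fails, and let $\mathcal{L}$ be the set of limit points of $(\mu^{*n}*\delta_x)$. Let $k$ be the least dimension of a torsion coset charged by an element of $\mathcal{L}$. By Proposition~\ref{pr:limit}, $k<d$. Let $\beta>0$ be the supremum of $\nu(H)$ over $\nu\in\mathcal{L}$ and torsion cosets $H$ of dimension $k$. Fix $\nu$ and $H$ with $\nu(H)\geq3\beta/4$.

For each $j$ we can write $\nu=\mu^{*j}*\nu'$ with $\nu'\in\mathcal{L}$. Then $\nu'(g^{-1}H)\geq\beta/2$ for a set of $g$ of $\mu^{*j}$-measure at least $1/2$. At most $2/\beta$ cosets of dimension $k$ have $\nu'$-mass at least $\beta/2$. So one of them, say $H_j$, satisfies $\mu^{*j}\{g\mid gH_j=H\}\geq\beta/4$.

Let $V_j$ and $V$ be the rational subspaces directing $H_j$ and $H$. The condition $gV_j\subset V$ is a system of rational linear equations in $g$. For large $j$, Theorem~\ref{thm:escape} forces them to hold on all of $\G$. Thus $V=V_j$ is $\G$-invariant, and $H$ has a finite orbit.

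The union $Y$ of this orbit is a proper closed invariant set, so $x\notin Y$. It is homogeneous under the group generated by $\Gamma$ and the translations by $V$. It is also $\Gamma$-ergodic, because the absence of a compact part rules out finite orbits of nonzero characters of the subtorus. For such a set, and $\mu$ with a first moment, \cite[Theorem~B(i)]{BdS} provides for each $\eps>0$ a neighborhood of $Y$ of $\mu^{*n}*\delta_x$-measure less than $\eps$ for all $n$. Hence $\nu(Y)=0$, a contradiction.
\end{proof}

\section{Heavy-tailed examples}\label{sc:examples}

We prove Theorem~\ref{thm:examples}. The construction uses homoclinic points of a Pisot automorphism, together with one step that dominates all the others. The second device is familiar from the study of heavy-tailed walks on groups, see for instance \cite{FHTV}.

Let $T\in\SL_d(\Z)$ have a simple eigenvalue $\beta>1$ and all its other eigenvalues inside the open unit disc. The square of the companion matrix of $X^d-X^{d-1}-\dots-1$ will do. The number $\beta$ is an irrational algebraic number, so
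\[ x=\beta e_1\bmod\Z^d \]
is diophantine by Liouville's inequality. There is $\rho<1$ with $\norm{T^k(\beta-T)}\ll\rho^k$. For $u,v\in\SL_d(\Z)$,
\[ uT^kv(\beta e_1)=uT^{k+1}ve_1+uT^k(\beta-T)ve_1, \]
and the first term is an integer vector. Therefore
\begin{equation}\label{eq:homoclinic}
d(uT^kvx,0)\ll\rho^k\norm{u}\norm{v}.
\end{equation}

Let $\mu_0$ be the uniform measure on a finite symmetric generating set of $\SL_d(\Z)$. Our measures are mixtures of $\mu_0$ and of Dirac masses at powers $T^k$, $k\geq1$. Give weight $1$ to a step drawn from $\mu_0$ and weight $k$ to a step $T^k$. The logarithm of the norm of a step is at most a constant times its weight. By \eqref{eq:homoclinic}, there is thus a constant $B\geq1$ such that
\begin{equation}\label{eq:dominant}
d(x_n,0)\leq e^{-k/B}
\end{equation}
whenever one of the first $n$ steps is $T^k$ and the other weights add up to at most $k/B-1$.

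\begin{proof}[Proof of Theorem~\ref{thm:examples}]
(i) Start from $n_0=k_0=1$. Choose inductively $n_j\geq4^jn_{j-1}$, put $k_j=jn_jk_{j-1}$, and take $n_j$ so large that
\[ \frac{\varphi(\log\norm{T^{k_j}})}{n_j}=jk_{j-1}\,\frac{\varphi(\log\norm{T^{k_j}})}{k_j}\leq2^{-j}. \]
This is possible since $\log\norm{T^k}\asymp k$ and $\varphi(s)=o(s)$. Give probability $1/n_j$ to $T^{k_j}$ for each $j\geq1$, and the remaining mass to $\mu_0$. The $\varphi$-moment is then finite.

With probability $(1-\sum_{i\geq j}1/n_i)^{n_j-1}$, which tends to $1/e$, exactly one of the first $n_j$ steps is $T^{k_j}$ and all the others have weight at most $k_{j-1}$. These other weights add up to at most $k_j/j$. By \eqref{eq:dominant}, every limit point along the sequence $(n_j)$ gives mass at least $1/e$ to $0$.

\smallskip
(ii) Give probability $1/(2j(j+1))$ to $T^{k_j}$, where $k_j=(j!)^3$ and $j\geq1$, and the remaining mass to $\mu_0$. Let $I$ be the largest index $j$ occurring among the first $n$ steps. The probability that no index $j\geq n^{3/4}$ occurs is at most $(1-n^{-3/4}/4)^n$. The probability that some such index occurs twice is $\ll n^2\sum_{j\geq n^{3/4}}j^{-4}\ll n^{-1/4}$. So with probability tending to one, $I\geq n^{3/4}$ and $I$ occurs only once. The other weights then add up to at most $nk_{I-1}\leq I^{-5/3}k_I$. By \eqref{eq:dominant}, $x_n$ tends to $0$ in probability.

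\smallskip
(iii) Let $\mu$ be the average of $\mu_0$ and the law of $T^K$, where $\PP[K\geq k]=k^{-p}$ for $k\geq1$. The tail bound is clear. Let $\omega\geq1$ be the mean weight of a step. For $1\leq i\leq n$, consider the event that the $i$-th step has weight at least $B(2\omega n+1)$ and the other weights add up to at most $2\omega n$. These $n$ events are disjoint, and each has probability $\gg n^{-p}$ by Markov's inequality. So \eqref{eq:dominant} gives
\[ \PP[d(x_n,0)\leq e^{-n}]\gg n^{1-p}. \]
Let $H=\lceil n^p\rceil$. The Fej\'er kernel $\sum_{\abs{h}<H}(1-\abs{h}/H)e(hs)$ is nonnegative, and at least $H/2$ for $\abs{s}\leq1/(6H)$. Evaluating it at the first coordinate of $x_n$ and taking expectations, we get for large $n$
\[ \frac H2\,\PP[d(x_n,0)\leq e^{-n}]\leq1+H\max_{0<h<H}\abs{\widehat{\mu^{*n}*\delta_x}(he_1)}. \]
Since $1/H=o(n^{1-p})$, the lower bound follows.
\end{proof}

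\section{Conclusion}

\subsection{The algebraic assumptions}
Theorem~\ref{thm:main} keeps hypotheses (b) and (c) of \cite{HS}, so it does not contain the semisimple theorem of \cite{HS2}. For reducible walks with a first moment we have proved only the qualitative Theorem~\ref{thm:semisimple}. A quantitative version would require an analogue of Proposition~\ref{pr:major} in which the simple factors of $E$ are rescaled at different speeds.

\subsection{Other homogeneous spaces}
Effective equidistribution of random walks on simple homogeneous spaces has been obtained by B\'enard and He \cite{BH}. It would be interesting to know whether a bound like \eqref{eq:rate} holds there under a first moment, and whether Theorem~\ref{thm:stiff} has an analogue. Our proof of that theorem relies on the uniformity in the frequency in Lemma~\ref{lm:uniform}, which comes from the linearity of the action.

\end{document}
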